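\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\KP}{\mathcal{KP}}
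\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Cluster monomials and Coulomb branches]{Cluster monomials in the
canonical bases of $K$-theoretic Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantized $K$-theoretic Coulomb branch of a pair $(G,N)$ has a canonical
basis, defined by Cautis and Williams, which consists of the simple
Koszul-perverse coherent sheaves. Suppose that $G$ is simply-laced, $N$ is a
sum of minuscule representations, and the center of $G$ is large enough. We
prove that these sheaves form a monoidal categorification of an explicit
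quantum upper cluster algebra. In particular, the canonical basis contains all
the quantum cluster monomials.

The result applies to coherent Satake categories of types $ADE$ and, once a
flavor torus is adjoined, to all quiver gauge theories without loops.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cluster algebras and good bases}

Cluster algebras \cite{FZ02} and their quantizations \cite{BZ05} were designed
to describe canonical bases. The guiding expectation is that a canonical basis
of a cluster algebra contains all the cluster monomials.

This is known for several families. Qin \cite{Qin19} proved it for the
Berenstein--Zelevinsky basis \cite{BZ14} of an acyclic quiver, by comparing that
basis with the triangular basis of \cite{Qin17}. For the dual canonical bases of
quantum unipotent subgroups, it was proved in \cite{KKKO18,Qin17,Qin20}. A recent
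construction of common triangular bases is given in \cite{FL26}.

When a basis consists of the simple objects of a monoidal category, the
expectation becomes the notion of a \emph{monoidal categorification}
\cite{HL10}: the Grothendieck ring has a cluster structure, and each cluster
monomial is the class of a simple object.

\subsection{Cautis--Williams' canonical bases}

Let $G$ be a complex reductive group and $N$ a representation of $G$. Braverman,
Finkelberg and Nakajima \cite{BFN18} attached to this pair a space $\cR_{G,N}$.
Its equivariant $K$-theory is a ring under convolution, called the quantized
$K$-theoretic Coulomb branch. Cautis and Williams \cite{CW23} constructed an
abelian monoidal category $\KP_{G,N}$ of \emph{Koszul-perverse coherent sheaves}
on $\cR_{G,N}$. Its simple objects give a canonical basis of this ring. For
$N=0$, one recovers the coherent Satake category, which consists of the perverse
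coherent sheaves on the affine Grassmannian.

\begin{Conj}[Cautis--Williams \cite{CW19,CW23}]\label{conj:CW}
The category $\KP_{G,N}$ is a monoidal cluster categorification when $N=0$, and
when $(G,N)$ is the gauge theory of a quiver.
\end{Conj}

They proved this for $(\GL_n,0)$ in \cite{CW19} and for $(\GL_2,\C^2)$ in
\cite{CW23}. Further special cases, including certain star-shaped quivers, have
been treated recently, cf.\ \cite{Liu26} and the references there. For
simply-laced $G$ and $N=0$, Dumanski \cite{Dum24} constructed the exact sequences
which were expected to be the first exchange relations.

\subsection{Cluster structures on Coulomb branches}

The relevant quivers come from physics, where they are called BPS quivers
\cite{ACC14}. For $N=0$, they are the quivers of $Q$-systems \cite{DFK09}. For a
quiver gauge theory without loops, Schrader and Shapiro \cite{SS19} constructed
a cluster structure on the Coulomb branch algebra. That result concerns the
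algebra and not its canonical basis.

To categorify a seed, one needs a commuting family of real simple objects, with
one object for each vertex of the BPS quiver. Each irreducible summand of $N$
contributes a vertex. We obtain the corresponding object from a central
cocharacter of $G$ which scales this summand and fixes the others. The same
cocharacters allow us to lift the remaining objects from the case $N=0$.

\subsection{Results}

Let $G$ be connected, reductive and simply-laced. Fix a maximal torus $T$ with
character lattice $X^*$ and cocharacter lattice $X_*$. Let $\alpha_i$,
$i\in\Delta$, be the simple roots, and write $i\sim j$ for adjacent vertices of
the Dynkin diagram. Let
\[
N=\bigoplus_{a\in A}N_a ,
\]
where each $N_a$ is irreducible and minuscule. This means that its weights form
one orbit of the Weyl group; characters are allowed. Denote the lowest weight of
$N_a$ by $\chi_a$. We assume the following throughout.

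\begin{enumerate}
\item[(A)] The $\alpha_i$ and the $\chi_a$ together form part of a basis of
$X^*$, and the simple coroots $\alpha_i^\vee$ form part of a basis of $X_*$.
\end{enumerate}

This condition only concerns the center. Any simply connected simply-laced
group, with any collection of minuscule representations, acquires it when its
center is enlarged, cf.\ Section \ref{sub:quiver}.

Let $Q_{G,N}$ be the quiver with vertices $(i,0)$, $(i,1)$ for $i\in\Delta$ and
$a$ for $a\in A$, and with the following arrows:
\begin{itemize}
\item two arrows $(i,1)\to(i,0)$;
\item an arrow $(i,0)\to(j,1)$ whenever $i\sim j$;
\item arrows $(i,0)\to a\to(i,1)$ whenever $\pair{\chi_a}{\alpha_i^\vee}\neq0$.
\end{itemize}
Let $K$ be the Grothendieck ring of $\KP_{G,N}$ over $\Z[v^{\pm1}]$, where
$v=q^{1/2}$, cf.\ Section \ref{sub:KP}.

\begin{Thm}[Main result]\label{thm:main}
Under the above assumptions, the following hold.
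\begin{enumerate}[(1)]
\item The ring $K$ is the quantum upper cluster algebra of a seed whose unfrozen
part is $Q_{G,N}$.
\item Every quantum cluster monomial is the class of a real simple object of
$\KP_{G,N}$.
\item Every simple object has a shift whose class is pointed in all seeds, with
Laurent coefficients in $\N[v^{\pm1}]$. Its degrees in different seeds are
related by the tropical transformations. In each seed, the degree is a bijection
from the simple objects up to shift onto the degree lattice.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor:main}
The conclusions of Theorem \ref{thm:main} hold in the following cases.
\begin{enumerate}[(1)]
\item The coherent Satake category of any simply-laced group with connected
center and simply connected derived group.
\item The gauge theory of any framed quiver whose graph, including the framing,
is a forest.
\item The gauge theory of any framed quiver without loops, after a flavor torus
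of rank equal to the first Betti number of this graph is adjoined to the gauge
group.
\end{enumerate}
\end{Cor}

This proves Conjecture \ref{conj:CW} for simply-laced groups and for quivers
without loops, with two qualifications. First, the center has to be large enough
for (A). Second, the algebra we categorify is the upper cluster algebra; we do
not claim that it is generated by cluster variables.

The general strategy is that of Kang, Kashiwara, Kim and Oh \cite{KKKO18}, which
was adapted to coherent sheaves in \cite{CW19}. It requires a seed of simple
objects and a cluster structure on the Grothendieck ring, and our main task is
to provide both. For $N=0$, our seed is the one proposed in \cite{CW19}. Its
commutativity is deduced from the classical $Q$-system. The ring is identified
by a coprimality argument in the style of \cite{BFZ05}. To pass from one seed to
the next, we use the pointedness of simple objects, following Kashiwara and Kim
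\cite{KK19}, together with Qin's techniques of comparing degrees and codegrees
\cite{Qin24} and of multiplying by injective cluster variables
\cite{Qin17,Qin19}. In our setting, dual objects play the role of the injective
cluster variables, so that no green to red sequence is needed.

Our arguments do not show that the classes of simple objects are bar-invariant.
So the analog of the comparison in \cite{Qin19} remains a question.

\begin{Conj}
If $Q_{G,N}$ is injective-reachable, the basis in Theorem \ref{thm:main}(3) is
the common triangular basis in the sense of \cite{Qin17}.
\end{Conj}

For $(\GL_n,0)$, this follows from \cite{FF21}. Groups which are not
simply-laced and representations which are not minuscule are also outside the
scope of this paper.

\section{Preliminaries}

\subsection{Quantum cluster algebras}

We need the following special case of \cite{BZ05}. Let $M$ be a lattice with a
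unimodular skew-symmetric form $\Lambda$. Let $J$ be a finite set, divided into
the unfrozen vertices $J_\uf$ and the frozen vertices. A \emph{seed} $t$ consists
of a basis $(e_j)_{j\in J}$ of $M$ and a quantum torus
\[
\cT(t)=\bigoplus_{m\in M}\Z[v^{\pm1}]X^m,\qquad
X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'} .
\]
For $k\in J_\uf$, define $b_k\in M$ by $\Lambda(b_k,e_j)=\delta_{jk}$. Then the
$k$-th coordinate of $m\in M$ is $m_k=\Lambda(b_k,m)$. The $b_k$ are the columns
of the exchange matrix, and they form part of a basis of $M$. Put $X_j=X^{e_j}$
and $Y_k=X^{b_k}$. The \emph{cluster monomials} of $t$ are the $X^m$ with $m$ in
\[
M^+(t)=\{m\in M\mid m_k\geq0\text{ for all }k\in J_\uf\}.
\]
Thus the frozen variables are inverted.

Let $[x]_+=\max(x,0)$, applied to vectors coordinatewise. The mutation
$t'=\mu_kt$ replaces $e_k$ by $e_k'=-e_k+[-b_k]_+$ and replaces $X_k$ by
\[
X_k'=X^{e_k'}+X^{e_k'+b_k}.
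\]
The other $e_j$ and $X_j$ are unchanged. We write $X(t')^m$, $m\in M$, for the
monomials of $\cT(t')$. We have $b_k'=-b_k$, and $X(t')^m=X^m$ when $m_k=0$. The
\emph{upper cluster algebra} $\cU$ is the intersection of all the $\cT(t)$ in
their common skew field of fractions. Let $\cU_1$ denote the classical upper
cluster algebra over $\C$. Setting $v=1$ gives a map $\cU\to\cU_1$.

The \emph{support} of $\sum c_mX^m$ is the set of $m$ with $c_m\neq0$.

\begin{Lem}[{\cite[Sections 4 and 5]{BZ05}}]\label{lem:rank_one}
Let $t'=\mu_kt$ and $g\in M$.
\begin{enumerate}[(i)]
\item If $f\in\cT(t)\cap\cT(t')$, then the part of $f$ supported in $g+\Z b_k$
is the same in both tori.
\item If $g_k=-n\leq0$, then $X(t')^g$ is the product of $X^g$ and $n$ binomials
$1+v^cY_k$. An element of $\cT(t)$ supported in $g+\Z b_k$ belongs to $\cT(t')$
if and only if it is the product of $X(t')^g$ and a Laurent polynomial in $Y_k$.
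\item At $v=1$, we have $X^g=X(t')^g(1+Y_k)^{g_k}$.
\item We have $\cU=\cT(t)\cap\bigcap_{k\in J_\uf}\cT(\mu_kt)$.
\end{enumerate}
\end{Lem}

\begin{Def}[Pointed elements]
An element of $\cT(t)$ is \emph{pointed} at the \emph{degree} $g$ if its support
lies in $g+\sum_k\N b_k$ and its coefficient at $X^g$ is $1$. It is
\emph{copointed} at the \emph{codegree} $g$ if its support lies in
$g-\sum_k\N b_k$ and its coefficient at $X^g$ is $1$. The \emph{tropical
transformation} from $t$ to $\mu_kt$ is $\phi(g)=g+[g_k]_+b_k$.
\end{Def}

\subsection{Koszul-perverse sheaves}\label{sub:KP}

Let $\Gr=G(\!(z)\!)/G[\![z]\!]$ be the affine Grassmannian. For a dominant
coweight $\lambda$, let $\Gr_\lambda$ be the orbit of $z^\lambda$ under
$G[\![z]\!]$, and let $G_\lambda\subset G$ be the centralizer of $\lambda$.
Consider
\[
\cV=G(\!(z)\!)\times^{G[\![z]\!]}N[\![z]\!],\qquad
\cR_{G,N}=\{[g,n]\in\cV\mid gn\in N[\![z]\!]\}.
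\]
All sheaves are equivariant for $G[\![z]\!]$, the loop rotation, and the dilation
of $N$. Let $\Phi$ be the pushforward from $\cR_{G,N}$ to $\cV$, followed by the
derived restriction to the zero section $\Gr$.

\begin{Thm}[Cautis--Williams \cite{CW23}]\label{thm:CW}
The bounded derived category of equivariant coherent sheaves on $\cR_{G,N}$ has
a $t$-structure whose heart $\cC=\KP_{G,N}$ has the following properties.
\begin{enumerate}[(i)]
\item It is a rigid monoidal category of finite length under convolution $*$,
and it has a system of renormalized $r$-matrices. It is stable under the loop
shift and under the Koszul shift, which combines a dilation shift with $[1]$.
\item The heart $\cC^0=\KP_{G,0}$ consists of the sums of Koszul shifts of
perverse coherent sheaves on $\Gr$. The functor $\Phi$ is $t$-exact, and it
kills no nonzero object.
\item Up to these two shifts, the simple objects $S_{\lambda,V}$ correspond to
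the pairs of a dominant coweight $\lambda$ and an irreducible representation $V$
of $G_\lambda$. The object $S_{\lambda,V}$ is supported over
$\overline{\Gr}_\lambda$. Over $\Gr_\lambda$, it is the pullback of the
equivariant bundle with fiber $V$ to the classical locus of $\cR_{G,N}$, shifted
by $[\frac12\dim\Gr_\lambda]$.
\end{enumerate}
\end{Thm}

Let $K$ and $K^0$ be the Grothendieck rings of $\cC$ and $\cC^0$, in which the
loop shift acts as $v$ and the Koszul shift acts as $1$.\footnote{As in
\cite{CW19,CW23}, the loop rotation is replaced by its double cover, and
complexes on the components of $\Gr$ with odd-dimensional orbits are graded by
half-integers. When comparing with ordinary $K$-theory, we let $[\frac12]$ act as
$\sqrt{-1}$.} They are free over $\Z[v^{\pm1}]$, with bases given by the simple
objects up to shift. The functor $\Phi$ induces a ring homomorphism $K\to K^0$
\cite{BFN18}. Let $K_1$ and $K_1^0$ be the specializations at $v=1$, with complex
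coefficients. Notice that an object is simple as soon as its class at $v=1$ is
that of a simple object.

Suppose that $\pair{\chi_a}{\lambda}\geq0$ for all $a$. Then the restriction of
$\cV$ to $\overline{\Gr}_\lambda$ is contained in $\cR_{G,N}$. So a complex $F$
on $\overline{\Gr}_\lambda$ pulls back to a complex $\widetilde F$ on
$\cR_{G,N}$ with $\Phi\widetilde F=F$. We call $\widetilde F$ the \emph{lift} of
$F$. By Theorem \ref{thm:CW}(ii), the lift of a simple object of $\cC^0$ is a
simple object of $\cC$.

\subsection{Renormalized $r$-matrices}

Here we work in $\cC$ or $\cC^0$. A simple object $R$ is \emph{real} if $R*R$ is
simple. The following facts were proved for quiver Hecke algebras in
\cite[Section 3 and Theorem 4.1.1]{KKKO18}. They were extended to rigid
categories with renormalized $r$-matrices in \cite[Section 4]{CW19}.

\begin{Thm}\label{thm:R}
There is a function $\rho$ on pairs of simple objects, invariant under shifts
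and with values in a discrete subgroup of $\Q$, with the following properties.
\begin{enumerate}[(R1)]
\item If $S'$ is a composition factor of $S_1*S_2$, then
\[
\rho(S,S')\leq\rho(S,S_1)+\rho(S,S_2),\qquad
\rho(S',S)\leq\rho(S_1,S)+\rho(S_2,S).
\]
\item Let $R$ be real. Then $d(R,S):=\rho(R,S)+\rho(S,R)\geq0$. Equality holds
if and only if $R*S$ is simple, and if and only if $[R]$ and $[S]$ commute up to
a power of $v$. In this case, we say that $R$ and $S$ \emph{commute}, and we have
$[R][S]=v^{2\rho(R,S)}[S][R]$.
\item Let $R$ be real. Among the composition factors $S'$ of $R*S$, counted with
multiplicity, at most one has $\rho(R,S')=\rho(R,S)$, and at most one has
$\rho(S',R)=\rho(S,R)$. If $d(R,S)>0$, no factor has both properties.
\item Let $R$ be real. Its two duals can be named $R^\sharp$ and $R^\flat$ so
that $\rho(S,R^\sharp)=\rho(R,S)$ and $\rho(R^\flat,S)=\rho(S,R)$.
\end{enumerate}
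\end{Thm}

The function $\rho$ is the loop degree of the $r$-matrix. We have rescaled it,
and ordered its arguments, so that the formula in (R2) holds. Property (R4)
follows by adjunction, because the $r$-matrix is, up to a scalar, the only
nonzero morphism from $R*S$ to a loop shift of $S*R$, and likewise for $S*R$.
Notice also that the unit is a composition factor of the product of $R$ with
either dual, in either order.

\begin{Lem}\label{lem:absorb}
Let $R_1,\dots,R_r$ be pairwise commuting real simple objects, and let $S$ be
simple. For suitable $n_i\geq0$, all composition factors of
$R_r^{*n_r}*\dots*R_1^{*n_1}*S$ commute with every $R_i$.
\end{Lem}

\begin{proof}
By (R1), multiplication by $R_i$ does not increase any $d(R_j,\,\cdot\,)$ on
composition factors. By (R3), it decreases $d(R_i,\,\cdot\,)$ as long as this is
positive.
\end{proof}

\subsection{Localization to the torus}

Let $W$ be the Weyl group. Write $w^\mu$, $\mu\in X^*$, for the characters of
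$T$. Let $\cD$ be the algebra with basis $u^\nu$, $\nu\in X_*$, over the field
$\C(v)(T)$, where $u^\nu u^{\nu'}=u^{\nu+\nu'}$ and
\[
w^\mu u^\nu=v^{2\pair{\mu}{\nu}}u^\nu w^\mu .
\]
It is an Ore domain. Its commutative version $\cF=\C(T)[X_*]$ is a unique
factorization domain. Localization at the $T$-fixed points $z^\nu$ of $\Gr$
gives ring homomorphisms
\[
K\to K^0\to\cD,\qquad K_1\to K_1^0\to\cF^W ,
\]
cf.\ \cite[Sections 5 and 6]{BFN18} and, for $K$-theory, \cite[Section 8]{FT19}.
We write elements of $\cF$ as $f=\sum f_\nu u^\nu$. For dominant $\lambda$ and
arbitrary $\nu$, put
\[
\tau_\lambda=\prod_{\alpha>0}\Big(\frac{\sqrt{-1}}{1-w^{-\alpha}}\Big)^{\pair{\alpha}{\lambda}},
\qquad
\varepsilon_\nu=\prod_{\chi}(1+w^{-\chi})^{[-\pair{\chi}{\nu}]_+},
\]
where $\chi$ runs over the weights of $N$. The element $\tau_\lambda$ accounts
for the tangent space of $\Gr_\lambda$ and the perverse shift. The element
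$\varepsilon_\nu$ is the Euler class of the fiber of $\cR_{G,N}$ inside the fiber
of $\cV$ at $z^\nu$.

By (A), the weights of $N$ are primitive, pairwise non-proportional, and not
proportional to roots. So the $1+w^{-\chi}$ are pairwise coprime irreducible
elements of $\C[T]$, and they are coprime to the $1-w^\alpha$.

\begin{Lem}\label{lem:localization}
\begin{enumerate}[(i)]
\item The class $f\in\cF$ of $S_{\lambda,V}$ only involves coweights congruent
to $\lambda$ modulo the coroots and lying in the convex hull of $W\lambda$.
Moreover, $f_\lambda=\varepsilon_\lambda\tau_\lambda\ch V$.
\item For any $f\in K_1$ and any $\nu$, we have
$f_\nu\in\varepsilon_\nu\,\C[T][(1-w^\alpha)^{-1}]_\alpha$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (i) is the localization formula applied to Theorem \ref{thm:CW}(iii). After
the $1-w^\alpha$ are inverted, the $T$-equivariant $K$-theory of $\cR_{G,N}$ is
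spanned by its fibers over the fixed points. The fiber over $z^\nu$ has class
$\varepsilon_\nu u^\nu$. This gives (ii).
\end{proof}

In particular, the homomorphisms above are injective, and we treat them as
inclusions.

Choose translation-invariant total orders on $X_*$ and $X^*$ in which the
positive coroots and roots are positive. Let $0\neq f\in K_1$, and let $\lambda$
be the largest coweight with $f_\lambda\neq0$. It is dominant. We call
$f_\lambda u^\lambda$ the \emph{top term} of $f$. By Lemma
\ref{lem:localization}(i),
\begin{equation}\label{eq:top}
f_\lambda\in\varepsilon_\lambda\tau_\lambda\,\C[T]^{W_\lambda},
\end{equation}
where $W_\lambda$ is the stabilizer of $\lambda$. Conversely, each element of
this space is the coefficient of $u^\lambda$ in a combination of the
$S_{\lambda,V}$. Let $\mu$ be the largest exponent in $f_\lambda/\tau_\lambda$,
and put
\[
\lead f=(\lambda,\mu)\in X_*\oplus X^* .
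\]
The map $\lead$ is additive on products. It is injective on the simple objects
up to shift, again by Lemma \ref{lem:localization}(i).

\subsection{Schubert varieties and $Q$-systems}

Complete the $\alpha_i,\chi_a$ to a basis of $X^*$. Denote the dual basis of
$X_*$ by $\omega_i,\zeta_a,\xi_1,\dots,\xi_r$. The $\omega_i$ are fundamental
coweights with $\pair{\chi_a}{\omega_i}=0$. The $\zeta_a$ and $\xi_p$ are
central.

By (A), the coroot lattice has a complement in $X_*$. Let $\kappa$ be the
symmetric form on $X_*$ which vanishes on this complement and satisfies
$\kappa(\alpha^\vee,\nu)=\pair{\alpha}{\nu}$ for all roots $\alpha$. It is well
defined because $G$ is simply-laced, and it is even and $W$-invariant. Let
$\iota:X_*\to X^*$ be the corresponding map. Then $\iota(\alpha^\vee)=\alpha$,
and the $\varpi_i:=\iota(\omega_i)$ are fundamental weights.

The form $\kappa$ determines an equivariant line bundle $\cL$ of level one on
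$\Gr$, whose fiber at $z^\nu$ has weight $\iota(\nu)$, cf.\ \cite{Zhu17}.
Tensoring with $\cL$ acts on $\cF$ by the automorphism
$u^\nu\mapsto w^{\iota(\nu)}u^\nu$. For dominant $\lambda$ and $l\in\Z$, put
\[
\cO_\lambda(l)=\cL^{\otimes l}|_{\overline{\Gr}_\lambda}\,[\tfrac12\dim\Gr_\lambda],
\qquad\cO_\lambda=\cO_\lambda(0).
\]
The varieties $\overline{\Gr}_\lambda$ and their convolution varieties are normal
and Cohen--Macaulay, with rational singularities \cite{Kum02,Fal03}. Hence
$\cO_\lambda(l)$ and its Serre dual are concentrated in one degree, and
$\cO_\lambda(l)$ is a simple perverse coherent sheaf \cite{AB10}. Its top term is
$\tau_\lambda w^{l\iota(\lambda)}u^\lambda$. The convolution maps are proper and
birational, so
\begin{equation}\label{eq:cartan}
\cO_\lambda*\cO_\mu\simeq\cO_{\lambda+\mu}.
\end{equation}
Twisting by $\cL$, we get $[\cO_\lambda(l)][\cO_\mu(l)]=[\cO_{\lambda+\mu}(l)]$
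at $v=1$. In particular, every $\cO_\lambda(l)$ is real.

The next relation is the $K$-theoretic form of the exact sequences in
\cite{Dum24}. We recall how it follows from the $Q$-system.

\begin{Lem}\label{lem:Q}
In $K^0_1$, we have
\[
[\cO_{\omega_i}(l+1)]\,[\cO_{\omega_i}(l-1)]
=[\cO_{2\omega_i}(l)]+[\cO_{2\omega_i-\alpha_i^\vee}(l)].
\]
\end{Lem}

\begin{proof}
By twisting, we may assume $l=0$. Let $f^{(l)}_\lambda\in\cF$ be the class of
$\cL^{\otimes l}|_{\overline{\Gr}_\lambda}$ without the shift. The orbits of
$2\omega_i$ and $2\omega_i-\alpha_i^\vee$ differ in dimension by $2$. So we must
show the vanishing of
\[
f=f^{(1)}_{\omega_i}f^{(-1)}_{\omega_i}-f^{(0)}_{2\omega_i}
+f^{(0)}_{2\omega_i-\alpha_i^\vee}.
\]
The homomorphism $\sigma_p:\cF\to\C(T)$, $u^\nu\mapsto w^{p\iota(\nu)}$, sends
$f^{(l)}_\lambda$ to the Euler characteristic of $\cL^{\otimes(l+p)}$ on
$\overline{\Gr}_\lambda$. For $p\geq0$, the higher cohomology of
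$\cL^{\otimes p}$ vanishes, and its sections are dual to an affine Demazure
module \cite{Kum02}. For $\lambda=\omega_i$, the character $Q_i(p)$ of the
sections, restricted to the derived group, is a Kirillov--Reshetikhin character
\cite{FoL07}. These characters satisfy
\[
Q_i(p+1)Q_i(p-1)=Q_i(p)^2-\prod_{j\sim i}Q_j(p)\qquad(p\geq1)
\]
by \cite{Nak03}, cf.\ also \cite{CV15}. Now
$2\omega_i-\alpha_i^\vee-\sum_{j\sim i}\omega_j$ is central, and the three terms
of $\sigma_p(f)$ have the same central character. Using \eqref{eq:cartan}, we
obtain $\sigma_p(f)=0$ for all $p\geq1$.

The coweights occurring in $f$ lie in one coset of the coroot lattice, and
$\iota$ is injective on this coset. So $f=0$ by the Vandermonde determinant.
\end{proof}

\section{Simple objects in monoidal seeds}

\begin{Def}
A seed $t$ is \emph{monoidal} if $K$ is a subalgebra of $\cT(t)$ and every
cluster monomial of $t$ is the class of a simple object of $\cC$.
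\end{Def}

We use the same symbol $X^m$ for such an object. It is real, and
$\rho(X^m,X^{m'})=\Lambda(m,m')$ by (R2). Support, degree and codegree of an
object refer to its class, and we disregard shifts when speaking of them. We
construct a monoidal seed in Section \ref{sec:seed}. In this section we explain
what follows from its existence.

\subsection{Basic results}

The following is an analog of the results of \cite{KK19}.

\begin{Prop}\label{prop:pointed}
Let $t$ be a monoidal seed, and let $S$ be a simple object.
\begin{enumerate}[(i)]
\item The coefficients of $[S]$ in $\cT(t)$ belong to $\N[v^{\pm1}]$.
\item A shift of $S$ is pointed, and a shift of $S$ is copointed. The degree $g$
and the codegree $h$ satisfy
\[
\Lambda(e_j,g)=\rho(X_j,S),\qquad\Lambda(h,e_j)=\rho(S,X_j)\qquad(j\in J).
\]
\item The degree and the codegree are bijections from the set of simple objects
up to shift onto $M$.
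\item If $S$ is real, the degree of $S^\sharp$ is $-h$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose $n=\sum_{k\in J_\uf}n_ke_k$ with the $n_k\geq0$ so large that $X^n[S]$ is
a combination of cluster monomials. These monomials are then the composition
factors of $X^n*S$, which proves (i).

Let $m$ be in the support of $S$. Applying (R1) to the factor $X^{n+m}$, we get
\begin{equation}\label{eq:bound}
\Lambda(e_j,m)\leq\rho(X_j,S).
\end{equation}
If $j$ is frozen, then $X_j$ is invertible and $X_j*S$ is simple. So equality
holds in this case, by (R2). Define $g\in M\otimes\Q$ by
$\Lambda(e_j,g)=\rho(X_j,S)$. Since $\Lambda(e_j,b_k)=-\delta_{jk}$, we obtain
\begin{equation}\label{eq:cone}
m=g+\sum_{k\in J_\uf}c_kb_k,\qquad c_k=\Lambda(e_k,g-m)\geq0 .
\end{equation}

We first treat $I_k:=X_k^\sharp$, for $k\in J_\uf$. By (R4), we have
$\rho(X_j,I_k)=\Lambda(e_k,e_j)$. So $g=-e_k$ for this object. The unit is a
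composition factor of $X_k*I_k$. Let $S'$ be any factor whose support contains
$0$. By \eqref{eq:bound} and (R1),
\[
0\leq\rho(X_k,S')\leq\rho(X_k,I_k)=0 .
\]
By (R3), the unit is the only such factor, and it occurs once. Therefore the
coefficient of $X^0$ in $X_k[I_k]$ is a power of $v$. Together with
\eqref{eq:cone}, this shows that $I_k$ is pointed at $-e_k$ up to shift.

Return to $S$. Let $I^n$ be the product of the $I_k^{*n_k}$ in some order. The
unit is a composition factor of $I^n*X^n$, so $S$ is a factor of $I^n*X^n*S$.
Hence $S$ is a factor of $I^n*X^{n+m}$ for some $m$ in the support of $S$. By
(R1), we get $\rho(X_j,S)\leq\Lambda(e_j,m)$ for all $j$. Comparing with
\eqref{eq:bound}, we see that $m=g$. So $g$ belongs to the support of $S$, and
$S$ is a factor of $I^n*X^{n+g}$ for every large $n$.

The object $I^n*X^{n+g}$ is pointed at $g$ up to shift. By (i), exactly one of
its composition factors has $g$ in its support, and the corresponding
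coefficient is a power of $v$. Therefore $S$ is pointed up to shift, and it is
the only simple object of degree $g$. The same product can be formed for any
$g\in M$, and then its distinguished factor has degree $g$. This proves (ii) and
(iii) for degrees.

For codegrees, exchange the arguments of $\rho$ and use the objects $X_k^\flat$.
Finally, (iv) follows from (ii) and (R4).
\end{proof}

A \emph{box} for $t$ is a subset of $M$ defined by inequalities
$c_j\leq\Lambda(e_j,m)\leq c_j'$, $j\in J$. It is finite. For example, the
segment $\{g+sb_k\mid0\leq s\leq n\}$ is a box.

\begin{Lem}\label{lem:box}
Let $t$ be a monoidal seed. If $f\in K_1$ is supported in a box, then it is a
linear combination of simple objects supported in this box.
\end{Lem}

\begin{proof}
By Proposition \ref{prop:pointed}(i), the support of a simple object does not
change at $v=1$. Expand $f$ in simple objects and fix $j$. Among the degrees $g$
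of the objects which occur, consider those with the largest value of
$\Lambda(e_j,g)$. Choose one of them which does not lie in $g'+\sum\N b_k$ for
any other such degree $g'$. The degrees are distinct, so the monomial $X^g$
cannot cancel in $f$. Hence $\Lambda(e_j,g)\leq c_j'$. It follows that all the
objects which occur satisfy this upper bound on their supports. The lower bound
follows in the same way from the codegrees.
\end{proof}

\subsection{Change of seeds}

\begin{Prop}\label{prop:mutation}
Assume that some seed is monoidal, that $K\subset\cU$, and that
$\cU_1\subset K_1$. Then the following hold.
\begin{enumerate}[(i)]
\item Every seed is monoidal.
\item We have $K=\cU$.
\item If the class of a simple object is pointed at $g$ in a seed $t$, then it
is pointed at $\phi(g)$ in $\mu_kt$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) Let $t$ be monoidal and $t'=\mu_kt$. Take $g\in M^+(t')$, so that
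$g_k=-n\leq0$. The cluster monomial $X(t')^g$ is supported, in $t$, on the
segment $\{g+sb_k\mid0\leq s\leq n\}$. Its specialization belongs to $K_1$. By
Lemma \ref{lem:box}, some simple object $S$ is supported on this segment. Since
$[S]\in\cT(t')$, Lemma \ref{lem:rank_one}(ii) shows that $[S]$ is a scalar
multiple of $X(t')^g$. The scalar is a power of $v$ by Proposition
\ref{prop:pointed}(ii). So $t'$ is monoidal.

(ii) Work in a fixed seed. Let $f\in\cU$, and choose a box containing its
support. Only finitely many simple objects $S$, up to shift, are supported in
the box. They are pointed at distinct degrees. After subtracting a
$\Z[v^{\pm1}]$-linear combination of them, we may assume that the coefficients
of $f$ at all these degrees vanish.

Suppose that $f\neq0$. Divisibility by $v-1$ is independent of the seed. So we
may divide $f$ by a power of $v-1$ and assume that its specialization is
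nonzero. This specialization lies in $\cU_1\subset K_1$. By Lemma
\ref{lem:box}, it is a nonzero combination of the objects $S$. But such a
combination has a nonzero coefficient at one of their degrees, a contradiction.

(iii) Let $[S]$ be pointed at $g$ in $t$, and put
$n=\sum_{j\in J_\uf}[-g_j]_+e_j$. Consider
\[
P=I^n*X^{n+g},
\]
with the objects $I_j=X_j^\sharp$ of the seed $t$. It is pointed at $g$ up to
shift, so $S$ is one of its composition factors.

We compute the degree of $P$ in $t'=\mu_kt$. For $j\neq k$, the degree and the
codegree of $X_j$ in $t'$ are $e_j$. The element
$X_k=X(t')^{e_k}+X(t')^{e_k+b_k}$ has degree $e_k+b_k$ and codegree $e_k$. By
Proposition \ref{prop:pointed}(iv), each $I_j$ has degree $-e_j$ in $t'$,
including $j=k$. So $P$ has degree $g+[g_k]_+b_k=\phi(g)$ in $t'$. By positivity,
the support of $S$ in $t'$ lies in $\phi(g)+\sum_j\N b_j'$.

Let $f$ be the part of $[S]$ supported on the line $g+\Z b_k$. By Lemma
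\ref{lem:rank_one}(i), its support in $t'$ lies in $\phi(g)-\N b_k$. At $v=1$,
we have
\[
f=X^gp(Y_k)=X(t')^g(1+Y_k)^{g_k}p(Y_k)
\]
for a polynomial $p$ with $p(0)=1$. Therefore $\deg p\leq[-g_k]_+$. By
positivity, $f$ has the same support before specialization. Hence $f=X^g$ if
$g_k\geq0$, and $f=X(t')^g$ if $g_k\leq0$, by Lemma \ref{lem:rank_one}(ii). In
both cases, its coefficient at $X(t')^{\phi(g)}$ is $1$.
\end{proof}

\section{Categorify the upper cluster algebra}\label{sec:seed}

It remains to verify the three hypotheses of Proposition \ref{prop:mutation}.

\subsection{The initial seed}

Put $M=X_*\oplus X^*$ and
\[
\Lambda\big((\lambda,\mu),(\lambda',\mu')\big)=\pair{\mu}{\lambda'}-\pair{\mu'}{\lambda}.
\]
Let $\theta_p$ run over a basis of the characters of $G$. The following table
defines a basis $(e_j)$ of $M$ and simple objects $X_j$ of $\cC$ with
$\lead X_j=e_j$.
\[
\renewcommand{\arraystretch}{1.4}
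\begin{array}{c|c|c|c}
j & e_j & X_j & b_j\\ \hline
(i,0) & (\omega_i,0) & \text{lift of }\cO_{\omega_i} & (\alpha_i^\vee,\alpha_i)\\
(i,1) & (\omega_i,\varpi_i) & \text{lift of }\cO_{\omega_i}(1) & (-\alpha_i^\vee,0)\\
a & (\zeta_a,0) & \text{lift of }\cO_{\zeta_a} & (0,\chi_a)\\ \hline
\text{frozen} & (\xi_p,0) & \text{lift of }\cO_{\xi_p} & \\
\text{frozen} & (0,\theta_p) & \text{unit twisted by }\theta_p &
\end{array}
\]
The frozen objects are invertible, because $\cO_{-\xi_p}$ also has a lift. The
identities $\Lambda(b_k,e_j)=\delta_{jk}$ are immediate from the definitions.
The matrix $(\Lambda(b_j,b_k))$ is that of the quiver $Q_{G,N}$. Here we use
that $c_{ai}:=-\pair{\chi_a}{\alpha_i^\vee}$ is $0$ or $1$.

\begin{Lem}\label{lem:commute}
For all dominant $\lambda$ and $\mu$, the object $\cO_\lambda*\cO_\mu(1)$ of
$\cC^0$ is simple.
\end{Lem}

\begin{proof}
Let $\gamma$ be the conjugation by $[\cO_\lambda]$ on the skew field of
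fractions of $\cD$. Let $S$ be any simple object. By Lemma \ref{lem:absorb},
some $[\cO_\lambda]^n[S]$ is a sum of classes which commute with $[\cO_\lambda]$
up to powers of $v$. So $[S]$ is a finite sum of eigenvectors of $\gamma$, and
the eigenvalues are powers of $v$.

By Lemma \ref{lem:Q}, the object $\cO_{\omega_i}(1)*\cO_{\omega_i}(-1)$ has
exactly two composition factors. They are shifts of $\cO_{2\omega_i}$ and
$\cO_{2\omega_i-\alpha_i^\vee}$. Both classes are fixed by $\gamma$, by
\eqref{eq:cartan}. So the product $[\cO_{\omega_i}(1)][\cO_{\omega_i}(-1)]$ is
fixed by $\gamma$.

In a skew field, the components of the two factors with the highest exponents of
$v$ in their eigenvalues have a nonzero product. The same holds for the lowest
exponents. Therefore each factor has only one component. So
$[\cO_{\omega_i}(1)]$ is an eigenvector of $\gamma$.

Up to shift, $\cO_\mu(1)$ is a product of objects $\cO_{\omega_i}(1)$ and an
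invertible object. Hence its class is an eigenvector as well. Now apply (R2).
\end{proof}

\begin{Lem}\label{lem:laurent}
Let $(Z_j)_{j\in J}$ be simple objects of $\cC$, invertible for frozen $j$.
Assume that all monomials in them are simple, and that the $\lead Z_j$ form a
basis of $M$. Then the $[Z_j]^{\pm1}$ generate a quantum torus which contains
$K$.
\end{Lem}

\begin{proof}
The $Z_j$ are real and pairwise commute. The monomials in them are pairwise
distinct simple objects, so their classes generate a quantum torus. By Lemma
\ref{lem:absorb}, it suffices to show that this torus contains every simple
object $S$ commuting with all the $Z_j$.

For every monomial $Z$ in the $Z_j$, the object $Z*S$ is simple by (R2). Choose
$Z$ so that $\lead Z+\lead S=\lead Z'$ for another monomial $Z'$. Then $Z*S$ is a
shift of $Z'$, because $\lead$ is injective on simple objects.
\end{proof}

\begin{Prop}\label{prop:initial}
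The objects $X_j$ define a monoidal seed $t_0$ with the form $\Lambda$.
\end{Prop}

\begin{proof}
The image in $K^0$ of a monomial in the $X_j$ is, up to a power of $v$, the
class of some $\cO_\lambda*\cO_\mu(1)$ twisted by a character of $G$. This
object is simple by Lemma \ref{lem:commute}. Since $\Phi$ is exact and kills no
nonzero object, the monomial is simple. By Lemma \ref{lem:laurent}, the ring $K$
lies in the quantum torus generated by the $X_j$.

It remains to compute the commutation factors, which can be read from the top
terms in $\cD$. If $e_j=(\lambda,\mu)$, the top term of $[X_j]$ is a scalar
multiple of $w^\mu o_\lambda$, where $o_\lambda$ is the top term of
$[\cO_\lambda]$. The $o_\lambda$ commute with each other by \eqref{eq:cartan},
and $w^\mu o_\lambda=v^{2\pair{\mu}{\lambda}}o_\lambda w^\mu$. This gives
$X_jX_{j'}=v^{2\Lambda(e_j,e_{j'})}X_{j'}X_j$.
\end{proof}

We are still free to shift the $X_j$. We will fix these shifts in Section
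\ref{sub:proof}.

\subsection{The first mutations}

In this subsection, we set $v=1$ and work in the field of fractions of $\cF$.

For each weight $\chi$ of $N$, let $\ord_\chi$ be the order of vanishing along
$1+w^{-\chi}=0$. The formula
\[
\psi_\chi\Big(\sum f_\nu u^\nu\Big)=\min_\nu\big(\ord_\chi f_\nu+\pair{\chi}{\nu}\big)
\]
defines a valuation on $\cF$. It is nonnegative on $K_1$ by Lemma
\ref{lem:localization}(ii). Put $\psi_a=\psi_{\chi_a}$. Since $N_a$ is
minuscule, $\psi_\chi$ agrees with $\psi_a$ on $\cF^W$ for every weight $\chi$
of $N_a$. On each $X_j$, the minimum defining $\psi_a$ is attained at the top
term. Hence
\begin{equation}\label{eq:psi}
\psi_a(X_j)=\delta_{aj}.
\end{equation}

\begin{Lem}\label{lem:member}
Let $f\in\cF^W$. Assume that $X^mf\in K_1$ for some $m\in M^+(t_0)$, and that
$\psi_a(f)\geq0$ for all $a\in A$. Then $f\in K_1$.
\end{Lem}

\begin{proof}
Let $f_\lambda u^\lambda$ be the top term of $f$, and write $m=(\lambda',\mu')$.
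The top term of $X^m$ is $\tau_{\lambda'}w^{\mu'}u^{\lambda'}$. Applying
\eqref{eq:top} to $X^mf$, we see that $f_\lambda/\tau_\lambda$ belongs to
$\C[T]$. It is divisible by $\varepsilon_\lambda$, because all the
$\psi_\chi(f)$ are nonnegative. It is also $W_\lambda$-invariant.

So some combination $f'$ of the $S_{\lambda,V}$ has the same top term as $f$.
The element $f-f'$ satisfies the same hypotheses, and we repeat the argument.
Only finitely many dominant coweights lie in the convex hull of the coweights of
$f$, so the process ends.
\end{proof}

\begin{Lem}\label{lem:coprime}
The elements $[\cO_{\omega_i}(l)]$, $i\in\Delta$, $l\in\Z$, are pairwise coprime
non-units in $\cF$.
\end{Lem}

\begin{proof}
The Newton polytope of $[\cO_{\omega_i}(l)]$, as a Laurent polynomial in $u$, is
the convex hull $\Pi_i$ of $W\omega_i$. Let $f$ be the greatest common divisor of
$[\cO_{\omega_i}(l)]$ and another element of the family. It is $W$-invariant up
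to a unit. So its Newton polytope $\Pi$ is a Minkowski summand of $\Pi_i$, and it
is $W$-invariant up to translation.

The Weyl chambers refine the normal fan of $\Pi$. The vertices of $\Pi$ attached
to the dominant chamber and to its $j$-th neighbor differ by $n_j\alpha_j^\vee$.
Here $n_j\in\N$, because $\alpha_j^\vee$ is primitive. By $W$-invariance, $\Pi$
is a point if all the $n_j$ vanish. These numbers are additive under Minkowski
sums, and they equal $\delta_{ij}$ for $\Pi_i$. Therefore either $f$ or
$[\cO_{\omega_i}(l)]/f$ is a unit.

So two elements of the family are coprime unless they differ by a unit. In that
case they have the same index $i$, and they are proportional over $\C(T)$. The
coefficients of $[\cO_{\omega_i}(l)]$ and $[\cO_{\omega_i}(l')]$ at a vertex
$\nu$ have the ratio $w^{(l-l')\iota(\nu)}$. It depends on $\nu$ unless $l=l'$.
\end{proof}

\begin{Lem}\label{lem:first}
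For each $k\in J_\uf$, the classical cluster variable $X_k'$ of $\mu_kt_0$
belongs to $K_1$. More precisely, up to frozen factors,
\[
X'_{(i,0)}=[\cO_{\omega_i}(2)],\qquad X'_{(i,1)}=[\cO_{\omega_i}(-1)],
\]
and we have $\psi_a(X_a')=0$.
\end{Lem}

\begin{proof}
Let $l\in\{0,1\}$. By comparing values of $\lead$, the two terms on the right
hand side of Lemma \ref{lem:Q} are the cluster monomials with exponents
\[
(2\omega_i,\,2l\varpi_i),\qquad(2\omega_i-\alpha_i^\vee,\,2l\varpi_i-l\alpha_i).
\]
Up to frozen factors, they are $X_{(i,l)}^2$ and
$\prod_{j\sim i}X_{(j,l)}\prod_aX_a^{c_{ai}}$. They have no common unfrozen
factor, and their exponents differ by $\pm b_{(i,1-l)}$. So Lemma \ref{lem:Q} is
the exchange relation at $(i,1-l)$. The resulting classes belong to $K_1$
because every $\cO_{\omega_i}(l')$ has a lift.

Now let $k=a$, and put $\lambda=\sum_ic_{ai}\omega_i$. Then
$\theta:=\iota(\lambda)+\chi_a$ is a character of $G$. Up to frozen factors, the
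monomials
\[
X^{(\lambda,0)}=[\cO_\lambda],\qquad
X^{(\lambda,-\chi_a)}=w^{-\theta}[\cO_\lambda(1)]
\]
are $\prod_iX_{(i,0)}^{c_{ai}}$ and $\prod_iX_{(i,1)}^{c_{ai}}$. Their exponents
differ by $b_a$. Since $X_a=u^{\zeta_a}$, the variable $X_a'$ is, up to a frozen
factor,
\[
f=u^{-\zeta_a}\big([\cO_\lambda]+w^{-\theta}[\cO_\lambda(1)]\big)\in\cF^W .
\]
The coweight $\lambda$ is minuscule, because $N_a$ is. So $f$ only involves the
coweights $\nu-\zeta_a$ with $\nu\in W\lambda$. For $\nu=\lambda$, the
coefficient is $\tau_\lambda(1+w^{-\chi_a})$, and
$\pair{\chi_a}{\lambda-\zeta_a}=-1$. For $\nu\neq\lambda$, we have
\[
\pair{\chi_a}{\nu}=\pair{\chi_a}{\nu-\lambda}=\kappa(\lambda,\lambda-\nu)
=\tfrac12\kappa(\lambda-\nu,\lambda-\nu)\geq1 .
\]
Hence $\psi_a(f)=0$. For $a'\neq a$, we have $\psi_{a'}(f)=\psi_{a'}(X_af)\geq0$
by \eqref{eq:psi}, since $X_af\in K_1$. So $f\in K_1$ by Lemma
\ref{lem:member}.
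\end{proof}

We attach valuations $\val$ to each $k\in J_\uf$. For $k=a$, we take $\psi_a$.
For $k=(i,l)$, we take the order of vanishing at any prime factor of $X_k$ in
$\cF$. The $X_a$ and the frozen variables are units of $\cF$. By
\eqref{eq:psi} and Lemmas \ref{lem:coprime} and \ref{lem:first}, each valuation
attached to $k$ satisfies
\begin{equation}\label{eq:val}
\val|_{K_1}\geq0,\qquad\val X_k>0,\qquad
\val X_k'=\val X_j=0\quad(j\neq k).
\end{equation}

\subsection{Proof of the main result}\label{sub:proof}

\begin{Lem}\label{lem:U_in_K}
We have $\cU_1\subset K_1$.
\end{Lem}

\begin{proof}
Let $f\in\cU_1$. Then $X^mf\in K_1$ for some $m\in M^+(t_0)$. In particular, $f$
is a $W$-invariant element of the field of fractions of $\cF$.

For each $k$, the element $f$ is a Laurent polynomial in the variables of
$\mu_kt_0$. So $\val f\geq0$ for every valuation attached to $k$, by
\eqref{eq:val}. The vertices $k=(i,l)$ account for all prime factors of $X^m$ in
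$\cF$, which shows that $f\in\cF$. The vertices $k=a$ give $\psi_a(f)\geq0$. Now
apply Lemma \ref{lem:member}.
\end{proof}

\begin{Lem}\label{lem:K_in_U}
After shifting the objects $X_j$ suitably, we have $K\subset\cU$.
\end{Lem}

\begin{proof}
Fix $k\in J_\uf$. Let $g\in M^+(\mu_kt_0)$, so that $g_k=-n\leq0$. The classical
cluster monomial $X^g(1+Y_k)^n$ belongs to $K_1$ by Lemma \ref{lem:first}. By
Lemma \ref{lem:box}, some simple object has the classical class $X^gp(Y_k)$,
where $p$ is a polynomial of degree at most $n$.

Let $\val$ be a valuation attached to $k$. By \eqref{eq:val} and the exchange
relation, $\val(1+Y_k)=\val X_k>0$. Hence $\val(Y_k-c)=0$ for $c\neq-1$. Since
$\val(X^gp(Y_k))\geq0$, the polynomial $p$ is divisible by $(1+Y_k)^n$. As
simple objects are pointed, we get $p=(1+Y_k)^n$. So every classical cluster
monomial of $\mu_kt_0$ is the class of a simple object.

In particular, there is a simple object $Z_k$ with
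\[
[Z_k]=X^{e_k'}+v^{n_k}X^{e_k'+b_k}
\]
for some $n_k\in\Z$. All monomials in $Z_k$ and the $X_j$, $j\neq k$, are
simple, because this can be checked at $v=1$. The vector $\lead Z_k$ is $e_k'$
or $e_k'+b_k$, so it forms a basis together with the $e_j$, $j\neq k$. By Lemma
\ref{lem:laurent}, the ring $K$ lies in the quantum torus generated by $Z_k$ and
these $X_j$.

Shifting the $X_j$ multiplies each $X^m$ by $v^{\ell(m)}$, where $\ell:M\to\Z$
is an arbitrary linear map. The $b_k$ form part of a basis of $M$. So we can
arrange that all the $n_k$ vanish. Then $[Z_k]$ is the quantum cluster variable
$X_k'$ up to a power of $v$, and $K\subset\cT(\mu_kt_0)$ for all $k$. We
conclude by Lemma \ref{lem:rank_one}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypotheses of Proposition \ref{prop:mutation} hold by Proposition
\ref{prop:initial} and Lemmas \ref{lem:U_in_K} and \ref{lem:K_in_U}. Claim (1)
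is Proposition \ref{prop:mutation}(ii). Claim (2) is Proposition
\ref{prop:mutation}(i), since the square of a cluster monomial is again a
cluster monomial. Claim (3) follows from Propositions \ref{prop:pointed} and
\ref{prop:mutation}(iii).
\end{proof}

\subsection{Pure gauge theories and quiver gauge theories}\label{sub:quiver}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $N=0$, condition (A) says that the center of $G$ is connected and its
derived group is simply connected. This gives (1).

A framed quiver has vertices $x$ with vector spaces $V_x$, and one more vertex
$\infty$ with $V_\infty=\C$. Each framing vector is an arrow incident to
$\infty$. Put
\[
G_0=\prod_{x\neq\infty}\GL(V_x),\qquad N_a=\Hom(V_{s(a)},V_{t(a)}),
\]
where $a$ runs over the arrows. If there are no loops, each $N_a$ is irreducible
and minuscule. Choose a spanning forest of the graph. Let $F$ be the torus with
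one factor $\C^*$ for each arrow $a$ outside this forest, acting on $N_a$ by
scaling. Put $G=G_0\times F$.

Modulo the roots, the character lattice of the maximal torus of $G_0$ has a
basis $(\epsilon_x)_{x\neq\infty}$. The class of $\chi_a$ is
$\epsilon_{t(a)}-\epsilon_{s(a)}$, where $\epsilon_\infty=0$. The vectors given
by the edges of a forest form part of a basis. Each remaining arrow has its own
factor of $F$. So (A) holds for $G$. This proves (3), and (2) is the case where
$F$ is trivial.
\end{proof}

\begin{Rem}
In case (3), the ring $K$ is graded by the coweights of $F$. Its part of degree
zero is the flavor deformation of the Coulomb branch of $(G_0,N)$, cf.\
\cite[Section 3]{BFN18}. By Theorem \ref{thm:main}, this algebra is the degree
zero part of $\cU$, and its canonical basis contains all the cluster monomials
of degree zero.
\end{Rem}

\begin{Rem}
Let $H$ be any simply connected simply-laced semisimple group, with maximal
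torus $T_H$ and center $Z$. The group $H_+=(H\times T_H)/Z$ has connected center
and derived group $H$. Any minuscule representations $N_a$ of $H$ extend to
$H_+$. Let the $a$-th factor of $(\C^*)^A$ scale $N_a$. Then
$G=H_+\times(\C^*)^A$ satisfies (A). So Theorem \ref{thm:main} also covers
exterior powers and tensor products of standard representations of distinct
factors in type $A$, the vector and half-spin representations in type $D$, and
the representations of dimensions $27$ and $56$ of $E_6$ and $E_7$.
\end{Rem}

\begin{Eg}[$G=\GL_2$]
We work at $v=1$. Let $\epsilon_1,\epsilon_2$ be the standard characters, and
write $w_i=w^{\epsilon_i}$, $u_1=u^{(1,0)}$, $u_2=u^{(0,1)}$. Take
$\omega=(1,0)$. Up to frozen factors, the two variables attached to the simple
root are
\[
x_0=\sqrt{-1}\,\frac{w_1u_1-w_2u_2}{w_1-w_2},\qquad
x_1=\sqrt{-1}\,\frac{w_1^2u_1-w_2^2u_2}{w_1-w_2}.
\]

For $N=0$, the quiver $Q_{G,N}$ is the Kronecker quiver. The frozen variables
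are $u_1u_2$ and $w_1w_2$. From $(x_1-w_1x_0)(x_1-w_2x_0)=-w_1w_2u_1u_2$, we
obtain
\[
w_1+w_2=\frac{x_1^2+w_1w_2\,x_0^2+w_1w_2\,u_1u_2}{x_0x_1}
=X^{(0,\epsilon_2)}(1+Y_1+Y_0Y_1).
\]
So the standard representation, placed at the base point of $\Gr$, is the simple
object of degree $(0,\epsilon_2)$. It is the element $X_\delta$ of the Kronecker
example in \cite{Qin19}, up to a frozen factor.

For $N=\C^2$, we have $\chi_a=\epsilon_2$ and $\zeta_a=(1,1)$. The variable
$X_a=u_1u_2$ is now unfrozen. Its mutation is, up to a frozen factor,
\[
\frac{x_0+(w_1w_2)^{-1}x_1}{u_1u_2}
=\sqrt{-1}\,\frac{(1+w_2^{-1})\,w_1u_2^{-1}-(1+w_1^{-1})\,w_2u_1^{-1}}{w_1-w_2}.
\]
The factors $1+w_i^{-1}$ are the Euler classes $\varepsilon_\nu$. They show that
this element belongs to $K_1$, although $(u_1u_2)^{-1}$ does not.
\end{Eg}

\end{document}
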